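\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pe}{P_{\rm e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\BEC}{BEC}
\DeclareMathOperator{\GL}{GL}

\title{Binary Linear Codes with Exactly Optimal Scaling:\\
Linear Time on the Erasure Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that on the binary erasure channel (BEC) the optimal scaling exponent $\mu=2$ is attained exactly, by binary linear codes that are encoded and decoded in linear time. At any gap $\eps$ to capacity, our codes of length $n$ have block error probability at most $2\exp(-c\eps^2n)$, where both $c$ and the work per bit are absolute constants. Block length $O(\log(1/\Pe)/\eps^2)$ therefore suffices for error probability $\Pe$. Polar codes with large kernels reach the exponent $2+\delta$, and LT codes come within logarithmic factors of the optimal block length, both in time $O(n\log n)$. Our codes are fountain codes whose degree distribution is matched to the cycle code of a random graph. A second construction, a tree of random kernels, removes the remaining constant factor. Its dimension is within $O(1)$ bits of that of the best code with the same length and error probability, and it is decoded in time $O(n^{9/8+\delta})$ for any $\delta>0$. Both constructions are randomized.
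\end{abstract}

\section{Introduction}

Reliable communication over a channel $W$ is possible at every rate $R$ below the capacity $I(W)$~\cite{Shannon}, but operating close to capacity requires long blocks. Fix the block error probability $\Pe$ and write $\eps=I(W)-R$ for the gap to capacity. A family of codes has \emph{scaling exponent} $\mu$ if block length $n=O(1/\eps^\mu)$ suffices. Random codes have $\mu=2$, and no family does better. The question is whether this performance is compatible with fast encoding and decoding.

For the binary erasure channel, Fazeli, Hassani, Mondelli and Vardy~\cite{FHMV} proved that polar codes with large kernels achieve $\mu=2+\delta$ for any fixed $\delta>0$, with encoding and decoding in time $O(n\log n)$. Their kernel size is exponential in $1/\delta$ and enters the bounds on both the block length and the running time. As they observe, this keeps their result from reaching $\mu=2$.

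In this paper we reach $\mu=2$, and we also lower the running time to $O(n)$. The dependence of the block length on $\Pe$ is of optimal order as well. We then ask for the optimal constant in front of $1/\eps^2$. We obtain it with a second family of codes, at the price of decoding time $O(n^{9/8+\delta})$.

These results have three limitations. We do not obtain the optimal constant and quasi-linear time in a single family. Our constructions are randomized, whereas the codes of~\cite{FHMV} are deterministic once a kernel has been fixed. Finally, we treat only the erasure channel.

The remainder of this section reviews earlier work and states our two results. Section~\ref{sec:outline} sketches the proofs. Section~\ref{sec:main} defines the linear-time codes and reduces Theorem~\ref{thm:linear} to a statement about peeling (Theorem~\ref{thm:inner}), which is proved in Section~\ref{sec:inner}. Section~\ref{sec:tree} treats the second family, and Section~\ref{sec:disc} lists open problems.

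\subsection{Background and context}

Let $\BEC(z)$ be the erasure channel with erasure probability $z$; its capacity is $1-z$. Let $2^{k^*(n,z,\Pe)}$ be the size of the largest code, linear or not, of length $n$ and error probability at most $\Pe$ on $\BEC(z)$. Polyanskiy, Poor and Verd\'u~\cite{PPV} showed that, for fixed $z,\Pe\in(0,1)$,
\begin{equation}\label{eq:ppv}
k^*(n,z,\Pe)=n(1-z)-\sqrt{nz(1-z)}\;Q^{-1}(\Pe)+O(1),
\end{equation}
where $Q$ is the Gaussian tail function. The quantity $z(1-z)$ is the \emph{dispersion} of the channel. Four lines of work approach \eqref{eq:ppv} with efficient algorithms.

\begin{description}
\item[Polar codes:] Ar{\i}kan's codes~\cite{Arikan} achieve capacity in time $O(n\log n)$. The exponent $2+\delta$ of~\cite{FHMV} was extended to all binary memoryless symmetric channels by Guruswami, Riazanov and Ye~\cite{GRY}. Wang and Duursma~\cite{WD} obtained gap $n^{-\rho}$ and error probability $\exp(-n^{\pi})$ on every discrete memoryless channel, in time $O(n\log n)$, for all $\pi,\rho>0$ with $\pi+2\rho<1$.

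\item[Fountain codes:] Luby's LT codes~\cite{Luby} recover $k$ message bits from $k+O(\sqrt k\ln^2(k/\Pe))$ received bits with $O(k\ln(k/\Pe))$ operations. On the BEC this gives a gap of $O(\log^2n/\sqrt n)$, which is already smaller than the gap in~\cite{FHMV}. It is the best proved bound for quasi-linear time that we know. Raptor codes~\cite{Raptor} add a precode and decode from $(1+\eps)k$ bits in time $O(k\log(1/\eps))$. Maatouk and Shokrollahi~\cite{MS} showed that the LT decoder has fluctuations of order $\sqrt k$ while a constant fraction of the message is undecoded.

\item[Sparse-graph codes of fixed rate:] The codes of~\cite{LMSS} approach capacity with $O(\log(1/\eps))$ operations per bit. Pfister, Sason and Urbanke~\cite{PSU} made the work per bit bounded as $\eps\to0$. Their analysis concerns the bit erasure probability in the limit of infinite length, and gives no scaling exponent.

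\item[Codes decoded by elimination:] Random linear codes attain \eqref{eq:ppv}, and decoding them amounts to solving a dense linear system of size $\Theta(n)$. Studholme and Blake~\cite{SB} report a constant number of excess bits for windowed codes, whose decoding time is of order $n^{3/2}$.
\end{description}

\subsection{Our main result: Optimal scaling and linear complexity}

Running times refer to a random-access machine with $O(\log n)$-bit words. In the cost of constructing a code, a random draw or an arithmetic operation on real numbers counts as one operation.

\begin{theorem}\label{thm:linear}
There is an absolute constant $c>0$ with the following property. Let $W=\BEC(z)$, let $0\le R<I(W)$, and put $\eps=I(W)-R$. For every $n$ there is a binary linear code of length $n$ and rate at least $R$ that is encoded and decoded in time $O(n)$, with block error probability at most
\[
2\exp(-c\,\eps^2n)
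\]
on $W$. In particular, the error probability is at most $\Pe$ as soon as
\[
n\ \ge\ \frac{\ln(2/\Pe)}{c\,\bigl(I(W)-R\bigr)^2}.
\]
A randomized algorithm that uses $O(n)$ operations in expectation outputs such a code with probability at least $0.9$. The constants in $O(n)$ are absolute.
\end{theorem}

Since $Q^{-1}(\Pe)^2\sim2\ln(1/\Pe)$ as $\Pe\to0$, equation \eqref{eq:ppv} shows that the dependence on both $\eps$ and $\Pe$ is optimal, up to a factor depending on $z$. The theorem also allows $\eps$ and $\Pe$ to vary with $n$. On the BEC it thus reaches the line $\pi+2\rho=1$ excluded in~\cite{WD}, up to a constant factor in the exponent. The codes are rateless, and in that form they reduce Luby's overhead to $O(\sqrt{k\ln(1/\Pe)})$ (Theorem~\ref{thm:fountain}).

Our second result attains \eqref{eq:ppv} itself. Let $\omega$ be the exponent of matrix multiplication over $\F$. The bound $\omega\le9/4$ was proved over $\mathbb C$ in~\cite{OpenAI}, and over every field in~\cite[Theorem~1.1]{AvdBZ}.

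\begin{theorem}\label{thm:disp}
Fix $z,\Pe\in(0,1)$ and $\omega'>\omega$. For all large $n$ there is a binary linear code of length $n$ and dimension $k^*(n,z,\Pe)-O(1)$ whose error probability on $\BEC(z)$ is at most $\Pe$. It is encoded in time $O(n\log^2n)$, and maximum-likelihood decoding takes time $O\bigl((n\log n)^{\omega'/2}\bigr)$. In particular, the decoding time can be made $O(n^{9/8+\delta})$ for any $\delta>0$.
\end{theorem}

The bound on $\omega$ is used only in the last sentence of the theorem.

\subsection{A primer on peeling}

A \emph{constraint} is a list of bits, possibly with repetitions, whose sum over $\F$ is known. If exactly one entry of the list is unknown, the constraint reveals that entry. The \emph{peeling decoder} applies this rule until it no longer can. The set of bits it recovers depends neither on the order of the steps nor on the values of the bits, and this set can only grow when constraints are added. With a counter for each constraint and a queue, peeling takes time linear in the total length of the lists.

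An LT code transmits sums of randomly chosen bits, so that each received bit is a constraint. The number of terms in the sum is its \emph{degree}. A Raptor code first expands the message with a precode, whose parity checks supply further constraints. Our first construction has this form.

\section{Outline of the Proof}\label{sec:outline}

\noindent{\bf Step 1: An exactly matched precode.}
An LT code needs logarithmic average degree merely to involve every bit. A precode of constant rate removes this need, but we cannot afford to waste a constant fraction of its checks. We use the cycle code of a random graph with vertex degrees $2$ and $3$, and solve for the degree distribution that keeps peeling exactly critical from start to finish. The solution has nonnegative coefficients and a finite mean (Lemma~\ref{lem:series}). The idea of obtaining bounded complexity from an exact match with untransmitted bits is due to~\cite{PSU}.

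\medskip
\noindent{\bf Step 2: Independent clocks.}
When the number of received bits is Poisson, the whole decoding process can be driven by independent clocks attached to the half-edges of the graph. Peeling can then stop only if a sum of exponential variables, or one of five empirical distribution functions, strays from its mean (Lemma~\ref{lem:clocks}). This combines the Poisson hypergraph model of Darling and Norris~\cite{DN} with the exponential clocks of Sellke~\cite{Sellke} and of Janson and {\L}uczak~\cite{JL}.

\medskip
\noindent{\bf Step 3: An integrable safety margin.}
When a fraction $y$ of the precode is still unknown, the relative fluctuations are of order $1/\sqrt{ky}$. We add a margin of order $\gamma y^{-3/4}$ to the matched distribution. Since $3/4<1$, this costs only $O(\gamma k)$ extra received bits. Since $3/4>1/2$, the failure probabilities on the dyadic scales of $y$ sum to $\exp(-\Omega(\gamma^2k))$, with no logarithmic loss. Choosing a margin according to the size of the fluctuations is a design principle from~\cite{Luby,Raptor}. Peeling leaves $O(\gamma^{4/3}k)$ bits unknown, and an outer code in the style of Spielman~\cite{Spielman} recovers them with redundancy $O(\gamma k)$.

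\medskip
\noindent{\bf The second construction.}
A large polarization kernel splits its outputs into frozen bits, information bits and a few undecided bits. A polar code sends the undecided bits to separate later kernels, and each of these needs its own margin. We keep the undecided bits together and merge blocks in pairs. A block of length $N$ then passes about $\sqrt N$ bits to its parent, and only the root needs a margin. The closest earlier construction that we know is the hierarchy of bundles of Edmonds and Luby~\cite{EL}, in which overflow from small bundles is absorbed by larger ones. The decoder follows the pattern of nested dissection~\cite{LRT,AY}.

\section{Main Result}\label{sec:main}

We first specify the degree distribution and the inner code. The function
\begin{equation}\label{eq:xt}
x=1-(1-t)^2\Bigl(1+\frac t3\Bigr)=\frac{5t-t^2-t^3}{3}
\end{equation}
has derivative $(1-t)(5+3t)/3$, so it is an increasing bijection of $[0,1]$. Let $t(x)$ be its inverse. For a parameter $0<\gamma\le1/40$, define
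\begin{equation}\label{eq:tau}
f(x)=\ln\Bigl(1+\frac{t(x)}3\Bigr),\qquad
g(x)=\frac{\gamma}{(1+\gamma^{4/3}-x)^{3/4}},\qquad
\tau(x)=f(x)+g(x).
\end{equation}
Here $f$ is the matched part and $g$ is the margin. The next lemma is proved in Section~\ref{sec:series}.

\begin{lemma}\label{lem:series}
On $[0,1]$ we have $\tau(x)=\sum_{d\ge1}\tau_dx^{d-1}$ with all $\tau_d\ge0$. Moreover,
\[
\frac19\le\int_0^1\tau(x)\,dx\le\frac19+4\gamma
\qquad\text{and}\qquad
\tau(1)=1+\ln\frac43 .
\]
\end{lemma}

It follows that $\Omega_d=\tau_d\big/\bigl(d\int_0^1\tau\bigr)$ is a probability distribution on $d\ge1$. Its mean is $\tau(1)/\int_0^1\tau<12$.

\begin{definition}[Inner code]\label{def:inner}
Let $h\ge1$ be an integer and put $M=9h$. Take $6h$ checks with two \emph{sockets} each and $2h$ checks with three sockets each. Pair the $2M$ sockets by a uniformly random perfect matching. This gives a multigraph with $8h$ vertices and $M$ edges. Each edge carries a bit, which is also the bit of its two sockets, and the bits of the sockets of each check must sum to zero.

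Each \emph{output bit} is generated independently: draw $d$ from $\Omega$, draw $d$ sockets independently and uniformly, and output the sum of their bits.
\end{definition}

To encode $h$ input bits, fix a spanning forest. More than $h$ edges lie outside it. Write the input on $h$ of these edges and zeros on the others. Moving from the leaves toward the roots, each check other than a root determines the bit on the edge to its parent. The root checks then hold as well, because the sum of all checks in a component counts every edge twice. This map is linear and takes time $O(h)$.

\begin{theorem}[Peeling the inner code]\label{thm:inner}
Given at least $(1+40\gamma)h$ output bits, in positions fixed in advance, peeling leaves fewer than $9\gamma^{4/3}h$ edges unknown with probability at least $1-13\exp(-\gamma^2h/384)$.
\end{theorem}

We defer the proof to Section~\ref{sec:inner}. The remaining edges are recovered by an outer code. Its construction adapts Spielman's recursion~\cite{Spielman} to erasures and to high rate.

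\begin{lemma}[Outer code]\label{lem:outer}
There is an absolute constant $A\ge1$ such that, whenever $1/k\le A\gamma\le1/8$, one can sample in time $O(k)$ a binary linear code of dimension $k$ and length $h\le(1+8A\gamma)k$ that is encoded in time $O(k)$. With probability at least $0.99$ the code is \emph{good}, meaning that it corrects every pattern of at most $18\gamma^{4/3}k$ erasures in time $O(k)$.
\end{lemma}

\begin{proof}
An \emph{$(a,b)$-hash} is the random linear map $\F^a\to\F^b$ in which each input is added to $20$ outputs, chosen independently and uniformly. Put $\theta=10^{-3}$, define $\nu\in(0,1)$ by $e\,320^5\nu^4=\theta$, and let $\sigma=\nu b^{5/4}a^{-1/4}$. We say that the hash \emph{expands} if every set of $s\le\sigma$ inputs is connected to at least $15s$ distinct outputs.

A set of size $s$ violates this condition only if at least $5s$ of its $20s$ choices repeat an earlier choice. That has probability at most $2^{20s}(20s/b)^{5s}$. The hash therefore fails to expand with probability at most
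\begin{equation}\label{eq:hash}
\sum_{1\le s\le\sigma}\Bigl(\frac{ea}{s}\Bigr)^{s}\Bigl(\frac{320s}{b}\Bigr)^{5s}
=\sum_{1\le s\le\sigma}\Bigl(\theta\,\frac{s^4}{\sigma^4}\Bigr)^{s}
\le\frac1\sigma\sum_{s\ge1}s\theta^s\le\frac{2\theta}{\sigma},
\end{equation}
and it always expands if $\sigma<1$.

Suppose that the hash expands, and that at most $\sigma$ inputs and $q$ outputs are erased. Let $s$ be the number of inputs still unknown after peeling. Their $20s$ connections reach at least $15s$ outputs, so at least $10s$ outputs receive exactly one of these connections. All such outputs must be erased. Hence $s\le q/10$.

For $r$ a power of two, we define an encoder $C_r:\F^r\to\F^{4r}$. Let $C_1$ be fourfold repetition, and for $r\ge2$ let
\[
C_r(u)=(u,\;w,\;P'w),\qquad w=C_{r/2}(Pu),
\]
where $P$ is an $(r,r/2)$-hash and $P'$ is a $(2r,r)$-hash. Both hashes have $\sigma\ge\nu r/3$. We claim that if all hashes expand, then $C_r$ corrects any $\nu r/3$ erasures. This is trivial for $r=1$. For $r\ge2$, peeling with $P'$ leaves at most $\nu r/30$ erasures in $w$. By induction we recover $Pu$, and peeling with $P$ then recovers $u$. Sampling, encoding and decoding all take time $O(r)$.

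Now put $A=54/\nu$, and let $r$ be the power of two in $[A\gamma k,2A\gamma k)$. Encode $u\in\F^k$ as $(u,C_r(P_0u))$, where $P_0$ is a $(k,r)$-hash. The length is $k+4r\le(1+8A\gamma)k$. If all hashes expand, we can recover first $P_0u$ and then $u$ whenever the number of erasures is at most
\[
\min\Bigl\{\frac{\nu r}{3},\ \nu r^{5/4}k^{-1/4}\Bigr\}
\ \ge\ \frac\nu3(A\gamma)^{5/4}k\ \ge\ 18\gamma^{4/3}k .
\]
The values of $\sigma$ in $C_r$ form two geometric sequences of ratio $2$, and only values $\sigma\ge1$ can cause a failure. By \eqref{eq:hash}, some hash fails to expand with probability at most $4\theta+4\theta+2\theta=0.01$.
\end{proof}

Composing the two codes gives the rateless form of our result. Put $B=8A+80$.

\begin{theorem}[Fountain codes with square-root overhead]\label{thm:fountain}
Let $1/k\le\gamma\le1/B$. Encode $k$ message bits with a good outer code, and encode the result with the random inner code. From any fixed set of at least $(1+B\gamma)k$ output bits, the message is recovered with probability at least
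\[
1-13\exp(-\gamma^2k/384)
\]
over the choice of the inner code. Producing a set of output bits, or decoding from it, takes time $O(k+D)$, where $D$ is the sum of their degrees.
\end{theorem}

\begin{proof}
The conditions of Lemma~\ref{lem:outer} hold, $\gamma\le1/40$, and $k\le h\le2k$. Also $(1+40\gamma)h\le h+80\gamma k\le(1+B\gamma)k$. By Theorem~\ref{thm:inner}, with the stated probability peeling leaves fewer than $18\gamma^{4/3}k$ edges unknown. The outer codeword is written on $h$ of the edges, so the outer code finishes the decoding. Every stage takes time $O(k+D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $c_1=1/(6144B^2)$ and $c=c_1/11$. If $2\exp(-c\eps^2n)\ge1$, uncoded transmission proves the claim. Otherwise $\eps n\ge\eps^2n\ge4B$. Let
\[
k=\bigl\lceil(R+\eps/4)\,n\bigr\rceil,\qquad\gamma=\frac{\eps n}{4Bk}.
\]
Then $1/k\le\gamma\le1/B$, and
\[
(1+B\gamma)k=k+\frac{\eps n}4\le(1-z)n-\frac{\eps n}4 .
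\]
In particular $k\le n$, so $\gamma^2k\ge\eps^2n/(16B^2)$.

We transmit the first $n$ output bits of the code in Theorem~\ref{thm:fountain}. By Hoeffding's inequality~\cite{Hoeffding}, fewer than $(1+B\gamma)k$ of them arrive with probability at most $\exp(-\eps^2n/8)$. The erasure pattern is independent of the code. For a good outer code, the error probability averaged over the inner code is therefore at most $14\exp(-c_1\eps^2n)$.

By Lemma~\ref{lem:outer} and two applications of Markov's inequality, with probability at least $0.97$ the outer code is good, the $n$ degrees sum to at most $1200n$, and the error probability is at most $1400\exp(-c_1\eps^2n)$. Such a code is encoded and decoded in time $O(n)$. Since $\min\{1,1400e^{-u}\}\le2e^{-u/11}$ for $u\ge0$, its error probability is at most $2\exp(-c\eps^2n)<1$. Success depends only on the erasure pattern, so the encoder is injective, and the rate is $k/n\ge R$.

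It remains to bound the cost of construction. The outer code, the matching and the forest take $O(n)$ operations. The function $f'$ is algebraic, so its coefficients satisfy a fixed linear recurrence with polynomial coefficients~\cite[Section~6.4]{Stanley}. The series $g$ is binomial, and $\int_0^1\tau$ is computed explicitly in Section~\ref{sec:series}. Hence $\Omega_1,\dots,\Omega_d$ can be computed with $O(d)$ operations, and drawing a degree by sequential search costs $O(d)$ operations when the result is $d$. The expected total is $O(n)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:inner}: Peeling the Inner Code}\label{sec:inner}

We first establish the properties of $\tau$. We then represent peeling by independent clocks, and finally bound their fluctuations on all scales at once.

\subsection{The matched degree distribution}\label{sec:series}

\begin{proof}[Proof of Lemma~\ref{lem:series}]
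Equation \eqref{eq:xt} can be written as $t=(3x+t^2+t^3)/5$. Iterating this map from $t=0$ produces polynomials in $x$ whose coefficients are nonnegative and increase from one iterate to the next. On $[0,1]$ they are bounded by $1$, and their limit solves \eqref{eq:xt}. Thus $t(x)$ is a power series with nonnegative coefficients. For $x<1$,
\[
f'(x)=\frac{3}{(3+t)(1-t)(5+3t)}=\frac{3}{15-t-11t^2-3t^3}
=\frac15\sum_{j\ge0}\Bigl(\frac{t+11t^2+3t^3}{15}\Bigr)^j .
\]
As $f(0)=0$, the coefficients of $f$ are nonnegative too, and by monotone convergence its series represents $f$ at $x=1$ as well. The binomial series $g$ also has nonnegative coefficients.

Integration by parts gives
\[
\int_0^1f\,dx=\int_0^1(1-x)f'(x)\,dx=\int_0^1\frac{(1-t)^2(1+t/3)}{3+t}\,dt=\frac19 .
\]
Also $\int_0^1g\,dx=4\gamma\bigl((1+\gamma^{4/3})^{1/4}-\gamma^{1/3}\bigr)\in[0,4\gamma]$. Finally, $f(1)=\ln(4/3)$ and $g(1)=1$.
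\end{proof}

The reason for choosing $f$ is the following identity. Define
\[
\varphi(v)=\frac{v^2(4-v)}{3},\qquad v_*(x)=\sqrt{1-x}\;e^{-f(x)/2}.
\]
By \eqref{eq:xt} and \eqref{eq:tau} we have $v_*(x)=1-t(x)$. Therefore
\begin{equation}\label{eq:match}
\varphi\bigl(v_*(x)\bigr)=1-x
\qquad\text{and}\qquad
v_*(x)^2\ge\tfrac34(1-x).
\end{equation}

\subsection{Peeling driven by independent clocks}

In the \emph{Poisson model}, the number of received output bits is Poisson with mean $M\int_0^1\tau$. Equivalently, each $d$-tuple of sockets is received a Poisson number of times with mean $(M\tau_d/d)(2M)^{-d}$, independently of the other tuples and of the matching.

We explore the graph one edge at a time. Put $x_j=j/M$ and $y_j=1-x_j$. Before step $j$, for $0\le j<M$, the set $S_j$ consists of the $2j$ sockets of the edges explored so far. Step $j$ has two parts.
\begin{enumerate}
\item \emph{Mark} each socket $s\notin S_j$ for which some received tuple has exactly one entry outside $S_j$, that entry being $s$. Marks are permanent.
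\item Call a socket outside $S_j$ \emph{active} if it is marked, or if it is the only socket of its check outside $S_j$. Select the first active socket in a fixed order. If there is none, we say that step $j$ \emph{stalls}, and select the first socket outside $S_j$. Reveal the partner of the selected socket, and add both sockets to $S_j$ to form $S_{j+1}$.
\end{enumerate}
If none of the steps $0,\dots,j-1$ stalls, then peeling recovers all $j$ edges in $S_j$.

\begin{lemma}\label{lem:clocks}
In the Poisson model, the exploration can be realized on a probability space with the following random variables:
\begin{itemize}
\item independent labels $V_s$, one for each socket, uniform on $(0,1)$;
\item independent exponential variables $X_0,\dots,X_{M-1}$, where $X_j$ has rate $2M-2j-1$.
\end{itemize}
Call a socket \emph{$v$-heavy} if both it and some other socket of its check have labels at most $v$. Let $H(v)$ be the number of $v$-heavy sockets, and put $T_j=\tau(x_j)/2+X_0+\dots+X_{j-1}$. If step $j$ stalls, then
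\[
H\bigl(e^{-T_j}\bigr)\ge2My_j .
\]
\end{lemma}

The two families are not claimed to be independent of each other.

\begin{proof}
Fix $s\notin S_j$. The tuples whose only entry outside $S_j$ is $s$ have total mean
\[
\sum_{d\ge1}\frac{M\tau_d}{d}\cdot\frac{d\,(2j)^{d-1}}{(2M)^{d}}=\frac{\tau(x_j)}2 .
\]
Among them, the tuples inspected in earlier steps are exactly those whose only entry outside $S_{j-1}$ is $s$. The others have total mean $\Delta_j=(\tau(x_j)-\tau(x_{j-1}))/2$, where we set $\tau(x_{-1})=0$. These sets of tuples are disjoint for different $s$, and their counts are independent of the past. So, given the past, part 1 marks each unmarked socket outside $S_j$ independently with probability $1-e^{-\Delta_j}$. In part 2, the partner is uniform among the other $2M-2j-1$ sockets outside $S_j$, which we call the \emph{candidates}.

Now give every socket an independent clock that rings at the points of a Poisson process of rate $1$. Divide time into consecutive windows, two for each step. The first window of step $j$ has length $\Delta_j$, and every socket outside $S_j$ that rings in it is marked. The second window lasts until some candidate rings, and that candidate becomes the partner. By the strong Markov property, this process has the transition probabilities found above, and the lengths $X_j$ of the second windows are independent exponentials with the stated rates. The first window of step $j$ ends at time $T_j$. Let $V_s=e^{-\xi_s}$, where $\xi_s$ is the time of the first ring of $s$.

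Suppose that step $j$ stalls, and let $s\notin S_j$. Since $s$ is unmarked, it has not rung in any first window. It was a candidate in every earlier second window and was never chosen, so it has not rung in those either. Hence $V_s\le e^{-T_j}$. Since $s$ is not active, its check contains another socket outside $S_j$, and the same bound holds for that socket. Thus all $2My_j$ sockets outside $S_j$ are $e^{-T_j}$-heavy.
\end{proof}

A socket is $v$-heavy with probability $v^2$ if its check has two sockets, and with probability $v^2(2-v)$ if its check has three. Consequently,
\begin{equation}\label{eq:EH}
\E H(v)=12h\,v^2+6h\,v^2(2-v)=2M\varphi(v).
\end{equation}

\subsection{Two maximal inequalities}

Both of the following bounds are standard; for the first, see~\cite{Wellner}.

\begin{lemma}\label{lem:max}
\begin{enumerate}
\item[(a)] Let $Y_1,\dots,Y_m$ be i.i.d.\ with continuous distribution function $p$, and let $N(v)$ be the number of $Y_i$ that are at most $v$. For $p_0,\eta\in(0,1]$,
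\[
\P\bigl\{N(v)>(1+\eta)\,m\,p(v)\text{ for some $v$ with }p(v)\ge p_0\bigr\}\le\exp(-mp_0\eta^2/3).
\]
\item[(b)] Let $X_0,\dots,X_{J-1}$ be independent exponential variables with $\sum_i(\E X_i)^2\le V$. For $u>0$,
\[
\P\Bigl\{\sum_{i<j}(X_i-\E X_i)\le-u\text{ for some }j\le J\Bigr\}\le\exp\bigl(-u^2/(2V)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume that the $Y_i$ are uniform on $(0,1)$. Then $N(v)/v$ is a martingale as $v$ decreases from $1$ to $p_0$. Apply Doob's maximal inequality to $\exp(\lambda p_0N(v)/v)$ with $\lambda=\ln(1+\eta)$. Since $\E e^{\lambda N(p_0)}\le e^{mp_0\eta}$, the probability is at most $\exp\bigl(-mp_0((1+\eta)\ln(1+\eta)-\eta)\bigr)\le\exp(-mp_0\eta^2/3)$.

For (b), an exponential variable $X$ with mean $a$ satisfies $\E e^{-\lambda(X-a)}=e^{\lambda a}/(1+\lambda a)\le e^{\lambda^2a^2/2}$ for $\lambda\ge0$. Apply Doob's inequality with $\lambda=u/V$.
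\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Put $\Lambda=\gamma^2h/384$. We may assume $\Lambda\ge2$, since otherwise the claim is vacuous. We work first in the Poisson model. For each integer $i\ge0$ with $2^{-i}\ge\gamma^{4/3}$, let
\[
\eta_i=\frac{\gamma\,2^{3i/4}}8\le\frac18,
\]
and consider the two events
\begin{align*}
\mathcal A_i:&\quad X_0+\dots+X_{j-1}\ge\tfrac12\ln(1/y_j)-\eta_i\quad\text{for all $j$ with }y_j>2^{-i-1},\\
\mathcal B_i:&\quad H(v)\le(1+\eta_i)\,2M\varphi(v)\quad\text{for all $v\in[0,1]$ with }v^2\ge2^{-i-2}.
\end{align*}

\smallskip\noindent\emph{These events rule out a stall.}
Suppose that they all hold, and let $y_j\ge\gamma^{4/3}$. Choose $i$ with $2^{-i-1}<y_j\le2^{-i}$. Then
\[
g(x_j)=\gamma\,(y_j+\gamma^{4/3})^{-3/4}\ge\gamma\,(2\cdot2^{-i})^{-3/4}\ge4\eta_i .
\]
Together with $\mathcal A_i$, this gives $T_j\ge f(x_j)/2+\frac12\ln(1/y_j)+\eta_i$. Equivalently,
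\[
e^{-T_j}\le v,\qquad\text{where }v=v_*(x_j)\,e^{-\eta_i}.
\]
By \eqref{eq:match} we have $v^2\ge\frac34e^{-1/4}y_j\ge y_j/2\ge2^{-i-2}$, so $\mathcal B_i$ applies to $v$. Since $\varphi(v)/v$ is increasing on $[0,1]$, equation \eqref{eq:match} also gives $\varphi(v)\le e^{-\eta_i}y_j$. As $H$ is nondecreasing,
\[
H\bigl(e^{-T_j}\bigr)\le H(v)\le(1+\eta_i)\,e^{-\eta_i}\,2My_j<2My_j .
\]
By Lemma~\ref{lem:clocks}, step $j$ does not stall. This holds for every $j$ with $y_j\ge\gamma^{4/3}$, so peeling leaves fewer than $\gamma^{4/3}M=9\gamma^{4/3}h$ edges unknown.

\smallskip\noindent\emph{The probability of $\mathcal A_i$.}
Put $m_i=2^{-i-1}M$, and note that $\eta_i^2m_i=27\Lambda2^{i/2}$. In particular $\eta_im_i\ge1$. If $m=M-j>m_i$, then
\[
\sum_{l<j}\E X_l=\sum_{l=m+1}^{M}\frac1{2l-1}\ge\frac12\ln\frac{M+1}{m+1}
\ge\frac12\ln\frac1{y_j}-\frac1{2m}\ge\frac12\ln\frac1{y_j}-\frac{\eta_i}2,
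\]
and
\[
\sum_{l<j}(\E X_l)^2\le\sum_{l=m+1}^M\frac1{4l(l-1)}\le\frac1{4m_i}.
\]
By Lemma~\ref{lem:max}(b) with $u=\eta_i/2$, the event $\mathcal A_i$ fails with probability at most $\exp(-\eta_i^2m_i/2)\le\exp(-\Lambda2^{i/2})$.

\smallskip\noindent\emph{The probability of $\mathcal B_i$.}
Split the sockets into five families, according to the size of their check and their position within it. Each family has at least $2h$ members, all in different checks. Within a family, the values of $v$ at which the sockets become $v$-heavy are therefore i.i.d., with a continuous distribution function $p(v)\ge v^2$. Apply Lemma~\ref{lem:max}(a) to each family with $p_0=2^{-i-2}$. By \eqref{eq:EH}, the event $\mathcal B_i$ fails with probability at most
\[
5\exp\bigl(-2h\cdot2^{-i-2}\eta_i^2/3\bigr)=5\exp(-\Lambda2^{i/2}).
\]

\smallskip\noindent\emph{Summing over the scales.}
Since $2^{i/2}\ge1+\frac i2\ln2$ and $\Lambda\ge2$, the total failure probability in the Poisson model is at most
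\[
6\sum_{i\ge0}\exp(-\Lambda2^{i/2})\le6e^{-\Lambda}\sum_{i\ge0}2^{-i}=12e^{-\Lambda}.
\]

\smallskip\noindent\emph{Removing the Poisson assumption.}
The output bits are generated i.i.d., so we may take both the given outputs and those of the Poisson model to be initial segments of one i.i.d.\ sequence. By Lemma~\ref{lem:series}, the length of the Poisson segment has mean at most $(1+36\gamma)h$. A Poisson variable of mean at most $\lambda$ exceeds $\lambda+u$ with probability at most $\exp(-u^2/(2\lambda+2u))$. So this length exceeds $(1+40\gamma)h$ with probability at most $\exp(-4\gamma^2h)\le e^{-\Lambda}$. Otherwise the given outputs include those of the Poisson model, and peeling recovers at least as much from them. The total failure probability is at most $13e^{-\Lambda}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:disp}: A Tree of Random Kernels}\label{sec:tree}

\subsection{The construction}

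Fix integers $n\ge2$, $0\le r\le n$ and $L\ge1$, and put $\rho=r/n$. Arrange the $n$ code positions as the leaves of a binary tree, splitting each set of positions as evenly as possible. Let $N_v$ be the number of leaves below a node $v$. Put $w(N)=\sqrt{NL}+2L$. For every node other than the root, define
\[
a_v=\bigl\lfloor\max\{0,\ \rho N_v-w(N_v)\}\bigr\rfloor,\qquad
b_v=\bigl\lceil\min\{N_v,\ \rho N_v+w(N_v)\}\bigr\rceil .
\]
At the root, put $a_v=b_v=r$. A leaf has $a_v=0$ and $b_v=1$.

As a function of $N_v$, the expression under the floor is convex and vanishes at $0$, so it is superadditive. Likewise, the expression under the ceiling is concave and vanishes at $0$, so it is subadditive. Hence, if $v$ has children $v'$ and $v''$,
\begin{equation}\label{eq:ab}
a_{v'}+a_{v''}\le a_v\le b_v\le b_{v'}+b_{v''}.
\end{equation}
This also holds at the root, because $a_u\le\rho N_u\le b_u$ for every node $u$. Furthermore,
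\begin{equation}\label{eq:width}
b_v-a_v\le\min\{N_v,\ 2w(N_v)+2\}\le8\sqrt{N_vL}.
\end{equation}

\begin{definition}[Tree code]
Given a word in $\F^n$, assign to each node $v$ a \emph{state} of $b_v-a_v$ bits, as follows. The state of a leaf is its bit. An internal node $v$ concatenates the states of its children into a vector of length $\ell_v$. It multiplies this vector by a kernel $K_v$, drawn uniformly from $\GL(\ell_v,\F)$ and independently of the other kernels. Of the resulting bits,
\begin{itemize}
\item the first $a_v-a_{v'}-a_{v''}$ are \emph{frozen bits};
\item the next $b_v-a_v$ form the state of $v$;
\item the last $b_{v'}+b_{v''}-b_v$ are \emph{information bits}.
\end{itemize}
The code consists of the words for which all frozen bits are zero.
\end{definition}

These counts are nonnegative by \eqref{eq:ab}, and they sum to $\ell_v$. The subtree of $v$ contains $a_v$ frozen bits in total. The root has an empty state and all kernels are invertible, so a word corresponds bijectively to its $r$ frozen bits and $n-r$ information bits. Thus the code has dimension $n-r$.

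\begin{theorem}\label{thm:tree}
For every $\omega'>\omega$, the tree code is encoded in time $O(nL\log n)$ and has a maximum-likelihood decoder running in time $O((nL)^{\omega'/2})$. If a uniformly random set of $r-s$ positions is erased, where $0\le s\le r$, then decoding fails with probability at most
\[
2^{-s}+3n\,2^{-L}
\]
over the choice of the kernels and of the set.
\end{theorem}

\subsection{Encoding and decoding}

The encoder applies the precomputed matrices $K_v^{-1}$ from the root downward. By \eqref{eq:width} we have $\ell_v\le16\sqrt{N_vL}$. The cost is therefore $O(\sum_v\ell_v^2)=O(nL\log n)$.

For decoding, consider the words on the leaves below $v$ that agree with the channel output and make all frozen bits in the subtree of $v$ zero. Their states at $v$ form an affine space $\mathcal Y_v$, which we store as a point and a basis. At a leaf, $\mathcal Y_v$ is a single point or all of $\F$. At an internal node, we obtain $\mathcal Y_v$ by applying $K_v$ to $\mathcal Y_{v'}\times\mathcal Y_{v''}$, requiring the frozen bits to vanish, and projecting onto the state.

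After this upward pass, we descend from the root. Given a state in $\mathcal Y_v$, we solve a linear system to find states in $\mathcal Y_{v'}\times\mathcal Y_{v''}$ that produce it with zero frozen bits, and we read off the information bits of $v$. The result is a codeword that agrees with the channel output. On an erasure channel this is a maximum-likelihood decision.

Each node needs a bounded number of matrix products, basis computations and linear solves of size $O(\ell_v)$. Each of these takes $O(\ell_v^{\omega'})$ operations~\cite{IMH}. At depth $i$ there are at most $2^i$ internal nodes, and each has $N_v\le2n/2^i$. Since $\omega'>2$, the total time is
\[
O\Bigl(\sum_{i\ge0}2^i\,(nL/2^i)^{\omega'/2}\Bigr)=O\bigl((nL)^{\omega'/2}\bigr).
\]

\subsection{The probability of failure}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
The running times were established above. Decoding an erased set $E$ succeeds whenever no nonzero codeword is supported on $E$, and this property passes to subsets of $E$. If $s>L$, we may therefore add random erasures until $r-L$ positions are erased. So it suffices to prove the bound $2^{-s}+(3n-1)2^{-L}$ for $s\le L$.

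Let $e_v$ be the number of erasures below $v$. Its mean is $(r-s)N_v/n$, which lies in $[\rho N_v-L,\rho N_v]$. By Hoeffding's inequality for sampling without replacement~\cite{Hoeffding}, $e_v$ differs from its mean by more than $\sqrt{N_vL}$ with probability at most $2e^{-2L}\le2^{-L}$. There are $n-2$ internal nodes other than the root. Except with probability $(n-2)2^{-L}$, each of them therefore satisfies
\begin{equation}\label{eq:typical}
\bigl(a_v=0\ \text{ or }\ e_v\ge a_v+L\bigr)
\qquad\text{and}\qquad
\bigl(b_v=N_v\ \text{ or }\ e_v\le b_v-L\bigr).
\end{equation}
Fix a set $E$ with this property.

Let $Z_v$ be the space of words that are supported on the erased leaves below $v$ and make all frozen bits in the subtree of $v$ zero. Call $v$ \emph{regular} if
\[
\text{(i) }\dim Z_v=e_v-a_v,\qquad\text{(ii) distinct words of $Z_v$ have distinct states at $v$.}
\]
Leaves are regular. Condition on the kernels strictly below an internal node $v$, and suppose that both children are regular. The pairs of states arising from $Z_{v'}\oplus Z_{v''}$ then form a fixed subspace $U\subseteq\F^{\ell_v}$ of dimension $e_v-a_{v'}-a_{v''}$. The space $Z_v$ corresponds bijectively to the set of $u\in U$ for which the frozen bits of $K_vu$ vanish.

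Property (i) holds if the first $a_v-a_{v'}-a_{v''}$ rows of $K_v$ are linearly independent as functionals on $U$. A fixed nontrivial combination of rows is a uniformly random nonzero functional, so it vanishes on $U$ with probability at most $2^{-\dim U}$. By the union bound, (i) fails with probability at most $2^{a_v-e_v}$. It cannot fail if $a_v=0$.

Property (ii) fails only if the first $b_v-a_{v'}-a_{v''}$ bits of $K_vu$ vanish for some nonzero $u\in U$. For fixed $u\ne0$, the vector $K_vu$ is uniform among nonzero vectors. By the union bound, (ii) fails with probability at most $2^{e_v-b_v}$. It cannot fail if $b_v=N_v$, because then $v$ has no information bits and $K_v$ is invertible.

By \eqref{eq:typical}, a node other than the root is irregular while both its children are regular with probability at most $2\cdot2^{-L}$. At the root we need only (ii), which says that $Z_v=\{0\}$ because the state is empty. Given regular children, it fails with probability at most $2^{(r-s)-r}=2^{-s}$. The total failure probability is at most $2^{-s}+3(n-2)2^{-L}$.
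\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
Take $L=\lceil2\log_2n\rceil$ and
\[
r=\Bigl\lceil nz+\sqrt{nz(1-z)}\;Q^{-1}(\Pe)+C\Bigr\rceil,
\]
where $C$ is a constant to be chosen. Let $S$ be the number of erasures. Given $S$, the erased set is uniform. By Theorem~\ref{thm:tree}, the error probability averaged over the kernels is at most
\[
\P\{S\ge r\}+\sum_{s\ge1}2^{-s}\,\P\{S=r-s\}+\frac3n .
\]
Every point probability of $S$ is $O(n^{-1/2})$. By the Berry--Esseen theorem, the displayed expression is thus at most
\[
Q\Bigl(Q^{-1}(\Pe)+\frac{C}{\sqrt{nz(1-z)}}\Bigr)+\frac{C'}{\sqrt n},
\]
where $C'$ depends only on $z$. Since $Q$ has a negative derivative at $Q^{-1}(\Pe)$, a sufficiently large $C=C(z,\Pe)$ makes this at most $\Pe$ for all large $n$. Some choice of kernels does at least as well as the average. By \eqref{eq:ppv}, the dimension $n-r$ equals $k^*(n,z,\Pe)-O(1)$. The running times follow from Theorem~\ref{thm:tree}.
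\end{proof}

\section{Discussion and Open Problems}\label{sec:disc}

Theorem~\ref{thm:linear} shows that on the BEC the optimal order of block length and the optimal order of complexity can be achieved together. Several questions remain.

\smallskip\noindent$\bullet$ \emph{The dispersion in quasi-linear time.}
One would like a single family that attains the second-order term of \eqref{eq:ppv} and is decoded in quasi-linear time. We have neither constructed such a family nor ruled it out. Theorem~\ref{thm:disp} would give time $O(n^{1+\delta})$ for every $\delta>0$ if $\omega=2$. Its bottleneck is a dense linear system of size about $\sqrt n$ at the root. The peeling decoder avoids that system, but the margin we use to keep it running is of the same order as the dispersion term.

\smallskip\noindent$\bullet$ \emph{Other channels.}
Both decoders rely on the fact that the uncertainty left by erasures is an affine space. We do not know whether the exponent $2+\delta$ of~\cite{GRY,WD} can be lowered to $2$ on the binary symmetric channel, even with polynomial-time decoding.

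\smallskip\noindent$\bullet$ \emph{Explicit constructions.}
The codes of Theorem~\ref{thm:linear} are sampled in expected linear time, but we do not know how to construct them deterministically in polynomial time. The same is true of the kernels in Theorem~\ref{thm:disp}.

\smallskip\noindent$\bullet$ \emph{Constants.}
We have not optimized the constant $c$, and the value given by our proof is too small for practical use. The inner code itself is very sparse: its checks have at most three sockets, and its average output degree tends to $9\ln(4/3)\approx2.59$ as $\gamma\to0$. It would be interesting to determine the smallest overhead that peeling can achieve on the scale $\sqrt k$.

\end{document}
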